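\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}[theorem]{Result}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Plurisubharmonic polynomials and boundary uniqueness]
{Plurisubharmonic polynomials and boundary uniqueness at points of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
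\keywords{Burns--Krantz rigidity, finite type, jet determination, plurisubharmonic polynomial}
\subjclass[2020]{Primary 32H12, 32T25; Secondary 32V40}

\begin{abstract}
Let $p$ be a smooth, pseudoconvex, finite-type boundary point of a domain
$\Omega\subset\C^{n+1}$, $n\geq 1$. We show that a holomorphic map into $\Omega$, defined on
$\Omega$ near $p$, that agrees with the identity to a sufficiently high order at $p$ is the
identity. This proves a conjecture of Burns and Krantz, in a local form. We also show that smooth
CR diffeomorphisms of $\partial\Omega$ are determined by their $2$-jets at $p$. Both results rest
on the construction of a family of curves through $p$ along which $\partial\Omega$ rescales to a
homogeneous model that is strongly pseudoconvex at a general point.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

By H.~Cartan's uniqueness theorem, a holomorphic self-map of a bounded domain that agrees with the
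identity to first order at an interior point is the identity. There are two well-known boundary
counterparts of this. Burns and Krantz \cite{BK} showed that a holomorphic self-map $f$ of a
smoothly bounded, strongly pseudoconvex domain is the identity if $f(\zeta)=\zeta+O(|\zeta-p|^4)$
at one boundary point $p$. And by the work of \'E.~Cartan, Tanaka and Chern--Moser (see
\cite{CM}), a CR diffeomorphism between strongly pseudoconvex hypersurfaces is determined by its
$2$-jet at one point.

Suppose now that $\Omega\subset\C^{n+1}$ has $C^\infty$-smooth pseudoconvex boundary near $p$, and
that $p$ is of finite type in the sense of D'Angelo \cite{DA}. One is led to two problems:
\begin{itemize}
\item[(*)] Is there an integer $\ell$, depending on the geometry of $\partial\Omega$ at $p$, such
that the only holomorphic self-map of $\Omega$ with $f(\zeta)=\zeta+O(|\zeta-p|^\ell)$ is the
identity?
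\item[(**)] Are germs at $p$ of smooth CR diffeomorphisms of $\partial\Omega$ determined by their
$2$-jets, or at least by jets of some finite order?
\end{itemize}

That (*) has an affirmative answer is known as the Burns--Krantz conjecture; see \cite{Hu} and the
introduction of \cite{Zi}. Huang \cite{Hu} proved it for convex domains of finite type. Zimmer
\cite{Zi} treated all bounded convex domains with $C^2$ boundary, as well as automorphisms of
domains that carry a suitable invariant K\"ahler metric. Local versions at strongly pseudoconvex
points can be found in \cite{Hu} and \cite{BZZ}.

Most of what is known about (**) concerns \emph{real-analytic} hypersurfaces. For these, $2$-jets
suffice in $\C^2$ by Ebenfelt--Lamel--Zaitsev \cite{ELZ}, and jets of some finite order, depending
on the hypersurface, suffice in every dimension; see Lamel--Mir \cite{LM}. Kol\'a\v{r}, Meylan and
Zaitsev \cite{KMZ} extended the Chern--Moser method to points whose Catlin multitype model is
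holomorphically nondegenerate. Within that framework, Kim and Kol\'a\v{r} \cite{KK} obtained
$2$-jet determination under pseudoconvexity. For \emph{smooth} hypersurfaces there is the added
difficulty that a map might agree with the identity to infinite order. This has been overcome under
additional nondegeneracy hypotheses; see Ebenfelt \cite{Eb} and Bertrand--Della Sala--Lamel
\cite{BDL}.

The natural approach to either problem is to rescale $\partial\Omega$ to a weighted-homogeneous
model. But the model may have no Levi-nondegenerate point at all. Consider:

\smallskip
\noindent\emph{Example 1} (from \cite{BS}):
\[
2\re w+|z_1z_2|^8+\tfrac{15}{7}|z_1z_2|^2\re(z_1^6z_2^6)+|z_1|^{18}+|z_2|^{20}<0,
\]
\noindent\emph{Example 2:}
\[
2\re w+|z_1^2-z_2^3|^2+|z_2|^{20}<0.
\]
In each case the lowest-weight polynomial in $z$ depends on a single holomorphic function, and the
model has infinitely many independent symmetries. The situation improves if we rescale along a
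well-chosen family of curves. In Example~2, put $(z_1,z_2)=(t^3+yt^{17},t^2)$. The term of lowest
order in $t$ is then $(1+4|y|^2)|t|^{40}$, which is strictly plurisubharmonic in $(y,t)$ for
$t\neq0$. In Example~1, the curves $(t^4,yt^5)$ produce a term that is strictly plurisubharmonic at
a general point.

We shall show that such a family exists at \emph{every} pseudoconvex point of finite type, and use
it to answer (*) and (**) affirmatively. The construction is built on two ideas of Bharali and
Stens{\o}nes \cite{BS}, introduced for the purpose of bumping domains in $\C^3$. The first is to
detect the lines along which a homogeneous plurisubharmonic polynomial is harmonic by averaging it
over circles \cite[Proposition~2.2]{BS}. The second is that a plurisubharmonic polynomial that is
separately homogeneous in two variables is constant on the level curves of a monomial
\cite[Theorem~2.5]{BS}. (See \cite{Si} for higher-dimensional versions, and \cite{FS} for an
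algorithm that finds the curves of highest contact in $\C^3$.) We apply these ideas to spaces of
curves instead of lines.

\section{Statement of results}\label{S:results}

Throughout, $n\geq1$, $\Omega\subset\C^{n+1}$ is a domain, and $M=\partial\Omega$ is
$C^\infty$-smooth and pseudoconvex near $p$. An \emph{arc} is a non-constant holomorphic germ
$\sigma$ with $\sigma(0)=0$. We place $p$ at the origin, let $\rho$ be a local defining function,
and assume that the type
\[
\Delta:=\sup_\sigma\ \ord(\rho\circ\sigma)/\ord\sigma
\]
is finite. Let $N$ be the integer part of $\Delta$. After the usual removal of pluriharmonic terms,
we have holomorphic coordinates $(z,w)\in\C^n\times\C$ in which $\Omega=\{\rho<0\}$ near $0$, with
\begin{equation}\label{E:normal}
\rho=2\re w+R(z)+r_1(z)+(\im w)\,r_2(z,\im w).
\end{equation}
Here $R$ is a real polynomial of degree at most $N$ without pluriharmonic terms,
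$r_1=O(|z|^{N+1})$, and $r_2(0,0)=0$. The polynomial $R$ need not be plurisubharmonic. For an arc
$\sigma$ in $\C^n$, write $\kappa(\sigma):=\ord(R\circ\sigma)$. Since $N+1>\Delta$, testing the
type on $(\sigma,0)$ gives
\begin{equation}\label{E:type}
\kappa(\sigma)\leq\Delta\,\ord\sigma .
\end{equation}

Let $\J_m\cong\C^{nm}$ be the space of polynomial maps $y:\C\to\C^n$ of degree at most $m$ with
$y(0)=0$. With the convention $\kappa(0)=\infty$, set
\[
\Cc_m:=\{y\in\J_m:\kappa(y)\geq m\}.
\]
This set is defined by real polynomial equations. Our counterpart of \cite[Proposition~2.2]{BS} is:

\begin{proposition}\label{P:alg}
For every $m$, $\Cc_m$ is a complex algebraic subset of $\J_m$.
\end{proposition}

By a \emph{family} we mean a smooth, irreducible, locally closed algebraic subset $S\neq\{0\}$ of
some $\J_m$. Let $h$ be a polynomial or a formal series in $(z,\bar z)$. Expand $h(y(t))$, $y\in
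S$, in powers of $(t,\bar t)$. The homogeneous part of least degree that does not vanish
identically on $S\times\C$ is the \emph{leading form} $\widehat h$ of $h$, and its degree is its
\emph{weight}.

\begin{theorem}\label{T:model}
There exist an integer $m$, an affine family $S\subset\J_m$ of dimension $n-1$, and holomorphic
polynomials $q_1,\dots,q_n$ on $\C^n$, all depending only on $R$, such that:
\begin{enumerate}
\item[(a)] $d\widehat q_1,\dots,d\widehat q_n$ are linearly independent at every point of
$S\times\C^*$.
\item[(b)] $P:=\widehat R$ has weight $m$, is plurisubharmonic, and is not harmonic along any germ
of a complex curve in $S\times\C^*$. In particular, $P$ is strictly plurisubharmonic on a dense open
set.
\end{enumerate}
\end{theorem}

The proof proceeds as follows:
\begin{itemize}
\item \emph{Step 1:} For a sufficiently divisible $m$, the finitely many components of $\Cc_m$
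control the order of vanishing of every polynomial along every arc.
\item \emph{Step 2:} We choose one component, and polynomials $q_1,\dots,q_n$ for which this
component is extremal.
\item \emph{Step 3:} If $P$ were harmonic along a curve, we could follow that curve to a pole of
some $\widehat q_i$. This would produce an arc that contradicts Step~2.
\end{itemize}

A study of the symmetries of the model $\{2\re w+P=0\}$ gives the following result.

\begin{theorem}\label{T:formal}
Let $X\neq0$ be a formal holomorphic vector field at $0\in\C^{n+1}$ such that $X+\overline X$
preserves the ideal generated by the Taylor series of $\rho$. Then the $2$-jet of $X$ at $0$ is not
zero.
\end{theorem}

We can now state our answers to (*) and (**). The first is purely local: $\Omega$ need not be
bounded, and nothing is assumed about $\partial\Omega$ away from $p$.

\begin{maintheorem}\label{MT:BK}
Let $\Omega\subset\C^{n+1}$, $n\geq1$, be a domain whose boundary is smooth and pseudoconvex near a
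point $p$ of finite type. There is an integer $\ell$, depending only on the polynomial $R$ in
\eqref{E:normal}, with the following property. If $U$ is a neighbourhood of $p$ with $\Omega\cap U$
connected, and $f:\Omega\cap U\to\Omega$ is holomorphic and satisfies
\[
f(\zeta)=\zeta+O(|\zeta-p|^\ell)\quad\text{as }\zeta\to p,
\]
then $f$ is the identity.
\end{maintheorem}

\begin{maintheorem}\label{MT:jets}
Let $M,M'\subset\C^{n+1}$, $n\geq1$, be $C^\infty$-smooth real hypersurfaces, with $M$ pseudoconvex
and of finite type at $p$. Two germs at $p$ of smooth CR diffeomorphisms from $M$ to $M'$ that have
the same $2$-jet at $p$ are equal.
\end{maintheorem}

The sphere shows that the order $2$ is optimal. In contrast, our proof does not give an explicit
value of $\ell$, and we do not know whether $\ell=4$ always suffices.

\section{Some technical propositions}\label{S:tech}

We begin with the averaging argument of \cite{BS}, carried out on an arbitrary family.

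\begin{lemma}\label{L:lead}
Let $S$ be a family, and let $P=\widehat R$ have weight $d$. Then:
\begin{enumerate}
\item[(a)] As $s\to0^+$, $\rho_s(y,t,w):=s^{-d}\rho(y(st),s^dw)$ converges to $\rho_0:=2\re w+P$,
locally uniformly with all derivatives.
\item[(b)] $P$ is plurisubharmonic on $S\times\C$, and contains only terms $t^a\bar t^{\,b}$ with
$a,b\geq1$.
\item[(c)] The mean of $P(y,e^{i\theta}t)$ over $\theta$ equals $c(y)|t|^d$, where $c\geq0$ is a
real polynomial, $c\not\equiv0$ on $S$, and $\log c$ is plurisubharmonic on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be the least order of an arc in $S$. By \eqref{E:type}, $d<(N+1)e$. Hence
$\rho(y(st),s^dw)=s^d\rho_0+O(s^{d+1})$. The left-hand side is smooth in $(s,y,t,w)$, and (a)
follows.

The Levi form of $\rho_s$ is non-negative on the complex tangent spaces of $\{\rho_s=0\}$, since
this property survives holomorphic pullback. Letting $s\to0$, we see that $P$ is plurisubharmonic.
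The rest of (b) holds because $R$ has no pluriharmonic terms and $y(0)=0$.

If $P(y,\cdot)\not\equiv0$, then by (b) its Laplacian is non-negative and not identically zero. It
therefore has positive mean on the unit circle, so $c(y)>0$. The function $c(y)|t|^d$ is an average
of plurisubharmonic functions. Thus $c\,|e^h|^d$ is plurisubharmonic for every local holomorphic
function $h$ on $S$, which means that $\log c$ is plurisubharmonic.
\end{proof}

The next lemma is a standard polarisation argument; compare \cite{DF}.

\begin{lemma}\label{L:polar}
Let $u$ be a real polynomial on $\C^k$, let $Z\subset\C^k$ be a connected, locally closed complex
submanifold, and let $Z'$ be its complex Zariski closure. If $u=0$ on $Z$, then $u=0$ on $Z'$. If
$u|_Z$ is pluriharmonic, then $u|_{Z'}$ is the real part of a holomorphic polynomial.
\end{lemma}

\begin{proof}
Write $u=u(x,\bar x)$. If $u|_Z=0$, the identity theorem gives $u(x,\bar x')=0$ for all $x,x'\in
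Z$. Passing to the Zariski closure in one variable at a time, we get the same for $x,x'\in Z'$. If
$u|_Z$ is pluriharmonic and $a\in Z$, then $u(x,\bar x)-2\re u(x,\bar a)+u(a,\bar a)$ vanishes on
$Z$, and the first assertion applies to it.
\end{proof}

\begin{proof}[\textbf{The proof of Proposition~\ref{P:alg}}]
Let $\Cc$ be an irreducible component of the complex Zariski closure of $\Cc_m$, and suppose that
$\Cc\not\subset\Cc_m$. On the regular part $S$ of $\Cc$, $\widehat R$ then has weight less than
$m$. So the function $c$ of Lemma~\ref{L:lead} vanishes on $S\cap\Cc_m$. The zero set of $c$ in $S$
is the set where $\log c$ has Lelong number at least $1$. By Siu's theorem \cite{Siu} that such sets
are complex analytic, it is a complex-analytic subset of $S$.

The semialgebraic set $S\cap\Cc_m$ is Zariski dense in $\Cc$, and is a finite union of connected
real-analytic manifolds. One of these, $\Sigma$, is Zariski dense in $\Cc$, and then so is every
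non-empty open piece of $\Sigma$. Stratifying $\{c=0\}$ by its successive singular loci, we find a
connected complex submanifold $Z\subset\{c=0\}$ that contains such a piece. By Lemma~\ref{L:polar},
$c\equiv0$ on $\Cc$. This contradicts Lemma~\ref{L:lead}(c).
\end{proof}

The following is the form in which we need \cite[Theorem~2.5]{BS}. One of the two degrees of
homogeneity is negative here, so we give a proof.

\begin{lemma}\label{L:bihom}
Let $Q(s,\tau)=\sum c_{ab}(s)\tau^a\bar\tau^b$, summed over $a+b=m$ with $a,b\geq1$, be
plurisubharmonic on $\{0<|s|<\eps\}\times\C$. Assume that each $c_{ab}$ is a convergent power series
in $(s,\bar s)$ divided by a power of $|s|^2$. If $Q(\cdot,1)$ is harmonic, then every $c_{ab}$ is
bounded near $s=0$.
\end{lemma}

\begin{proof}
Otherwise, the least total degree in $(s,\bar s)$ that occurs in $Q$ is some $-k<0$. The limit
$Q_0(s,\tau)=\lim_{r\to0^+}r^kQ(rs,\tau)$ is not identically zero. It is plurisubharmonic on
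$\C^*\times\C$, it satisfies $|Q_0|\leq C|s|^{-k}|\tau|^m$, and $Q_0(\cdot,1)$ is harmonic. Along
each entire curve $u\mapsto(se^{mu},\tau e^{ku})$, $Q_0$ is bounded and subharmonic, hence constant.
So $Q_0(s,e^{ku})=Q_0(se^{-mu},1)$ is harmonic in $u$. Thus $Q_0(s,\cdot)$ is a harmonic polynomial
that has only mixed terms, whence $Q_0\equiv0$. This is a contradiction.
\end{proof}

We now carry out Step~1. The use of a family of ideals attached to $R$ goes back to D'Angelo
\cite{DA}.

\begin{lemma}\label{L:extremal}
Let $m=((2N)^n)!$. For every non-zero $q\in\C[z]$ and every arc $\sigma$ in $\C^n$, there is a
$y\in\Cc_m$ such that
\[
\frac{\ord(q\circ y)}{m}\leq\frac{\ord(q\circ\sigma)}{\kappa(\sigma)}.
\]
\end{lemma}

\begin{proof}
Consider the holomorphic polynomials of degree at most $N$ that vanish at $0$. Choose a basis
$(h_j)$ of this space such that those $h_j\circ\sigma$ that are not identically zero have distinct
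orders. Write $R=\sum H_{jk}h_j\bar h_k$, and let $I\subset\mathcal O_{\C^n,0}$ be the ideal
generated by the products $h_jh_k$ with $H_{jk}\neq0$. For every arc $\sigma'$,
\begin{equation}\label{E:ideal}
\ord_{\sigma'}I\leq\kappa(\sigma').
\end{equation}
Equality holds for $\sigma'=\sigma$, because the initial monomials of the non-zero functions
$(h_j\bar h_k)\circ\sigma$ are distinct. By \eqref{E:ideal} and \eqref{E:type}, $I$ has an isolated
zero. So do $n$ general linear combinations of its generators, and B\'ezout's theorem bounds the
multiplicity of $I$ by $(2N)^n$.

Let $\sum a_iF_i$ be the divisor of $I$ on its normalised blow-up. The multiplicity of $I$ is a
linear combination of the $a_i$ with positive integer coefficients, namely the degrees of the $F_i$;
see \cite[\S4.3]{Fu}. Hence every $a_i$ divides $m$. Put $\lambda=\min_i\ord_{F_i}(q)/a_i$. By
normality, $|q|\leq C|I|^\lambda$ near $0$, where $|I|$ is the sum of the moduli of the generators.
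Therefore $\lambda\leq\ord(q\circ\sigma)/\kappa(\sigma)$.

Take an index $i$ that realises $\lambda$, and a disc transversal to $F_i$ at a general point.
Project it to $\C^n$ and replace $t$ by $t^{m/a_i}$. We get an arc $\sigma'$ with
$\ord_{\sigma'}I=m$ and $\ord(q\circ\sigma')=\lambda m$. By \eqref{E:ideal}, $\kappa(\sigma')\geq m$.

Finally, write $\sigma'=y'+t^m\xi(t)$ with $\deg y'<m$, and expand $q(y'+t^m\xi)=\sum_\alpha
q_\alpha(t)\xi^\alpha$. For a general \emph{constant} $\xi\in\C^n$, this has order
$\min_\alpha\ord q_\alpha\leq\lambda m$. The map $y=y'+t^m\xi$ lies in $\Cc_m$ and is the one we
want.
\end{proof}

The last result of this section is a Harnack-type inequality for maps that are defined near a
strongly pseudoconvex point. Its proof uses small extremal discs, as in \cite{Hu} and \cite{BZZ}.

\begin{result}[Lempert, \cite{L1,L2}]\label{R:lempert}
Let $D$ be a smoothly bounded, strongly convex domain, and let $\xi'\neq\xi$ be points of $D$. There
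are holomorphic maps $\varphi:\D\to D$ and $\pi:D\to\D$ with $\pi\circ\varphi=\id$,
$\varphi(0)=\xi'$ and $\xi\in\varphi(\D)$. The $\frac12$-H\"older norm of $\varphi$ is bounded in
terms of the diameter of $D$, positive upper and lower bounds for the normal curvatures of $\partial
D$, and a lower bound for the distance from $\xi'$ to $\partial D$.
\end{result}

Here $\D$ is the unit disc. Let $\B$ be the unit ball of $\C^{n+1}$, and let $W:=\{\re\xi_1>0\}$. We
call a domain \emph{$\eps$-round} if it has the form $\{\xi\in2\B:r(\xi)<0\}$, where $r$ is smooth
and within $\eps$ of $|\xi|^2-1$ in $C^2(2\overline\B)$.

\begin{proposition}\label{P:harnack}
There are concentric closed balls $K_1\subsetneq K_2\subset\B\cap W$, a constant $C_0$ and a small
$\eps_0>0$ such that, for every $\eps_0$-round domain $D$ and every holomorphic map $g:D\cap W\to D$,
\[
\sup_{K_2}|g-\id|\leq C_0\sup_{K_1}|g-\id|.
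\]
\end{proposition}

\begin{proof}
Call a complex line \emph{admissible} if its intersection with $\overline\B$ lies in $W$. This is an
open condition. Since $n\geq1$, every point of $\B\cap W$ lies on an admissible line, namely one on
which $\xi_1$ is constant. Fix a closed ball $K_1\subset\B\cap W$. The points of $\B\cap W$ that lie
on an admissible line meeting the interior of $K_1$ form an open set, and this set contains $K_1$.
Choose $K_2$ inside it.

Suppose that no $C_0$ and $\eps_0$ work. Then there are $(1/j)$-round domains $D_j$, maps $g_j$ and
points $\xi^j\in K_2$ such that
\[
|g_j(\xi^j)-\xi^j|>j\delta_j,\qquad\delta_j:=\sup_{K_1}|g_j-\id|.
\]
Thus $\delta_j\to0$, and $g_j\to\id$ locally uniformly on $\B\cap W$ by Vitali's theorem. We may
assume that $\xi^j\to\xi$, and that the directions of $g_j(\xi^j)-\xi^j$ converge to a unit vector
$v$.

Let $\xi'\neq\xi$ be an interior point of $K_1$ such that the line $L$ through $\xi$ and $\xi'$ is
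admissible. Take $\varphi_j$ and $\pi_j$ from Result~\ref{R:lempert} for the points $\xi',\xi^j$ of
$D_j$. Along a subsequence, $\varphi_j\to\varphi$ uniformly on $\D$, and $\pi_j\to\pi$ locally
uniformly on $\B$. The limit $\varphi$ is a complex geodesic of $\B$ through $\xi'$ and $\xi$, so its
image is $L\cap\B$. Hence $\varphi_j(\D)\subset W$ for large $j$, and
\[
\psi_j:=\pi_j\circ g_j\circ\varphi_j
\]
is a self-map of $\D$. Near $0$, $\varphi_j$ takes values in $K_1$, so that
$|\psi_j(0)|+|\psi_j'(0)-1|=O(\delta_j)$.

It follows that $\psi_j=\id+O(\delta_j)$ on compact subsets of $\D$. Indeed, after composing with a
M\"obius map that is $O(\delta_j)$-close to the identity, we may assume that $\psi_j(0)=0$. Then
$1-\psi_j(u)/u$ has non-negative real part and is $O(\delta_j)$ at $0$, hence on compact sets.

Evaluating at $\pi_j(\xi^j)$ gives $\pi_j(g_j(\xi^j))-\pi_j(\xi^j)=O(\delta_j)$. Therefore
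$d\pi(\xi)v=0$. By the Schwarz lemma (move $\xi$ to the centre of $\B$), the kernel of $d\pi(\xi)$ is
the orthogonal complement of $\xi'-\xi$ for the Bergman metric of $\B$ at $\xi$. Since $\xi'$ ranges
over a non-empty open set, $v=0$. This is absurd.
\end{proof}

\section{The proof of Theorem~\ref{T:model}}\label{S:model}

Let $m$ be as in Lemma~\ref{L:extremal}.

\smallskip
\noindent\textbf{Step I.} \emph{The choice of a component.}

By Proposition~\ref{P:alg}, $\Cc_m$ has finitely many irreducible components $\Cc^1,\dots,\Cc^r$. The
condition $\kappa(y)\geq m$ does not involve the coefficient of $t^m$ in $y$. So the map
$(y,t)\mapsto y(t)$ from $\Cc^i\times\C$ to $\C^n$ is dominant for every $i$. Let $\nu_i(q)$ be the
order of $q\circ y$ for a general $y\in\Cc^i$. This is the restriction to $\C(z)$ of the valuation
$\ord_t$ of $\C(\Cc^i)(t)$. (Valuations arising in this way are studied in \cite{ELM}.)
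Lemma~\ref{L:extremal} says that
\begin{equation}\label{E:min}
\ord(q\circ\sigma)\geq\frac{\kappa(\sigma)}{m}\,\min_i\nu_i(q)
\end{equation}
for all non-zero polynomials $q$ and all arcs $\sigma$.

Discard components one at a time, for as long as this can be done without changing the function
$\min_i\nu_i$ on $\C[z]$. Let $\Cc^1$ be one of those that remain. There is then a polynomial
$q_0\neq0$ with $\nu_1(q_0)<\nu_i(q_0)$ for all the other remaining indices. Call $q$
\emph{extremal} if $\nu_1(q)=\min_i\nu_i(q)$. Then $q_0$ is extremal, and so is $q_0^kh$ for any
polynomial $h\neq0$ and all large $k$. Hence the leading forms on $\Cc^1$ of the extremal polynomials
generate the same field as those of all polynomials.

This field has transcendence degree at least $n$. Indeed, $\C(\Cc^1)(t)$ has transcendence degree
$\dim\Cc^1+1-n$ over $\C(z)$, and the extension of residue fields has no larger transcendence degree.
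So the residue field of $\nu_1$, which consists of quotients of leading forms of equal weight, has
transcendence degree at least $n-1$. Any leading form of positive weight is transcendental over it.

We can therefore choose extremal polynomials $q_1,\dots,q_n$ whose leading forms are algebraically
independent. Their weights $k_1,\dots,k_n$ are positive, since a leading form of weight $0$ is
constant. By \eqref{E:min},
\begin{equation}\label{E:ext}
\ord(q_i\circ\sigma)\geq k_i\,\kappa(\sigma)/m\quad\text{for every arc }\sigma.
\end{equation}

\smallskip
\noindent\textbf{Step II.} \emph{The choice of $S$.}

For a general $y_0\in\Cc^1$, the $\widehat q_i$ are non-zero at $(y_0,1)$ and have independent
differentials there. These differentials do not annihilate $\partial_t$. So they remain independent on
$L\oplus\C\partial_t$ for some $(n-1)$-dimensional subspace $L\subset T_{y_0}\Cc^1$. Let $S$ be an
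irreducible subvariety of $\Cc^1$ that is smooth at $y_0$ with tangent space $L$. Replace it by a
small affine Zariski neighbourhood of $y_0$. By homogeneity in $t$, (a) holds. Applying \eqref{E:ext}
to $y_0$ gives $\kappa(y_0)\leq m$. Since $S\subset\Cc_m$, the leading form $P$ of $R$ on $S$ has
weight $m$. It is plurisubharmonic by Lemma~\ref{L:lead}.

\smallskip
\noindent\textbf{Step III.} \emph{$P$ is not harmonic along any curve.}

Suppose otherwise. By Lemma~\ref{L:polar}, $P$ is harmonic along an irreducible \emph{algebraic}
curve $\Gamma\subset S\times\C^*$. By (a), some $\widehat q_i$ is non-constant on $\Gamma$. It
therefore has a pole, of order $a\geq1$ say, at some point of the smooth compact model of $\Gamma$.
Let $s$ be a local coordinate at that point. Near it, $\Gamma$ is parametrised by a meromorphic map
$s\mapsto(y_s,\theta(s))$. Lemma~\ref{L:bihom} applies to $Q(s,\tau)=P(y_s,\tau\theta(s))$, and gives
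\begin{equation}\label{E:bdd}
|P(y_s,\tau\theta(s))|\leq C|\tau|^m\quad\text{for small }s\neq0.
\end{equation}

For a large integer $l$, put $\sigma(s):=y_s(s^l\theta(s))$. This is holomorphic and vanishes at
$s=0$. The expansions of $R(y(t))$ and $q_i(y(t))$ have finitely many terms. Under our substitution,
the terms of degree $j$ in $(t,\bar t)$ become $O(|s|^{lj-b})$, with $b$ independent of $l$. So, for
$l>b$, \eqref{E:bdd} yields
\[
\kappa(\sigma)\geq lm,\qquad\text{whereas}\qquad\ord(q_i\circ\sigma)=lk_i-a.
\]
This contradicts \eqref{E:ext}.

Finally, if $\partial\bar\partial P$ had constant rank less than $n$ on an open set, its kernel would
integrate to complex submanifolds of positive dimension along which $P$ is pluriharmonic. So $P$ is
strictly plurisubharmonic on a dense open set. \qed

\section{The proof of Theorem~\ref{T:formal}}\label{S:formal}

We follow the scheme of \cite{KMZ}: first study the symmetries of the model that do not depend on $w$,
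and then ask how often they can be integrated in $w$. For multitype models, the restrictions that
pseudoconvexity places on such symmetries were found in \cite{KK}. Our model lives on $S\times\C^*$,
where those results do not apply, and we argue directly. We use one classical fact.

\begin{result}[see \cite{CM}]\label{R:CM}
At a Levi-nondegenerate point of a real-analytic hypersurface, the germs of holomorphic vector fields
whose real parts are tangent to the hypersurface form a finite-dimensional real vector space.
\end{result}

Fix the data of Theorem~\ref{T:model}, and put $\rho_0=w+\bar w+P$. Give $t$ weight $1$, $w$ weight
$m$, and functions on $S$ weight $0$. For $F\in\C[[z,w]]$, write $F^*=F(y(t),w)$. By (a), the Jacobian
of $(y,t)\mapsto y(t)$ is not identically zero. So $F^*=0$ implies $(\partial F)^*=0$ for every first
derivative $\partial F$, and by iteration $F=0$. Thus $F\mapsto F^*$ is injective.

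Let $\G\subset\C[S][t]$ be the graded algebra spanned by the leading forms of elements of $\C[[z]]$.
Its weight-zero part is $\C$. Let $\G_+$ be its part of positive weight. Expand $R$ as in
Lemma~\ref{L:extremal}, now using a basis $(h_j)$ whose leading forms are linearly independent. This
shows that $P$ is a Hermitian form in the $\widehat h_j$. Hence
\[
P=\sum_{j=1}^r\epsilon_j|f_j|^2,\qquad\epsilon_j=\pm1,
\]
with linearly independent $f_j\in\G_+$. Let $V$ be the span of $1,f_1,\dots,f_r$.

Let $\g_\mu$ be the real vector space of algebraic vector fields $Z$ on $S\times\C^*\times\C$ that
raise weights by $\mu$, preserve $\G[w]$, and satisfy $\re(Z\rho_0)=0$ on $\{\rho_0=0\}$. Then
$\g=\bigoplus\g_\mu$ is a graded Lie algebra. It is finite-dimensional by Theorem~\ref{T:model}(b) and
Result~\ref{R:CM}, and it contains $T:=i\partial_w\in\g_{-m}$.

We call $Y\in\g_\mu$ \emph{rigid} if $[T,Y]=0$. In that case $Y=A+b\,\partial_w$, where $A$ is a vector
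field on $S\times\C^*$ and $b\in\G$, and
\begin{equation}\label{E:rigid}
Y\rho_0+\overline Y\rho_0=0
\end{equation}
identically. If $Y\rho_0=b+AP$ is constant, then applying $\bar\partial$ shows that $A$ lies in the
kernel of $\partial\bar\partial P$, so $A=0$. In particular, $Y\rho_0=0$ only if $Y=0$.

\smallskip
\noindent\textbf{Step I.} \emph{The flow of a rigid field.}

Read \eqref{E:rigid} as an identity in $\G\otimes\overline\G$, and reduce the first factor modulo $V$.
We obtain $[b]\otimes1+\sum\epsilon_j[Af_j]\otimes\bar f_j=0$. Hence $b\in V$ and $AV\subset V$. So the
vector $E=(1,f_1,\dots,f_r)$ satisfies $AE=BE$ for a constant matrix $B$. Let $H$ be the Hermitian form
$H(x)=\sum_{j\geq1}\epsilon_j|x_j|^2$, and define
\[
P_\tau(y,t):=H\big(e^{\tau B}E(y,t)\big),\qquad\tau\in\C.
\]
For small $\tau$, this is $P$ composed with the local flow of $A$.

\smallskip
\noindent\textbf{Claim.} \emph{$P_\tau(y,t)$ is plurisubharmonic in $(y,t,\tau)\in S\times\C^*\times\C$.}

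\smallskip
Let $\mathcal Z$ be the Zariski closure of the image of $E$. Since $P=H\circ E$ is plurisubharmonic,
$H$ is non-negative on the tangent spaces of a dense, smooth, Zariski-open set
$\mathcal Z'\subset\mathcal Z$. The map $e^{\tau B}E$ takes values in $\mathcal Z$ for small $\tau$,
and hence for all $\tau$. Off a proper analytic subset, it takes values in $\mathcal Z'$. The claim
follows by continuity.

\smallskip
\noindent\textbf{Step II.} \emph{Let $Y\in\g_\mu$ be rigid and non-zero. If $\mu=0$, assume that $A|_V$
is nilpotent. Then $\mu=-m/k$ for an integer $k\geq1$, and $Y^k\rho_0$ is a non-zero constant.}

If $\mu\neq0$, then $A|_V$ is automatically nilpotent, since the weights occurring in $V$ are bounded.
So there is a largest $k\geq1$ with $Y^k\rho_0\neq0$. By \eqref{E:rigid},
\[
2\re(e^{\tau Y}w)+P_\tau=e^{\tau Y}e^{\bar\tau\overline Y}\rho_0
=\sum_{j=0}^k\frac{(2i\im\tau)^j}{j!}\,Y^j\rho_0 .
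\]
This function is plurisubharmonic by Step~I. Dilating $\tau$, we see that $Q(y,t)(\im\tau)^k$ is
plurisubharmonic, where $Q:=i^kY^k\rho_0$ is real. Its Levi determinant in the variables $(t,\tau)$
gives
\begin{equation}\label{E:det}
(k-1)\,Q\,Q_{t\bar t}\geq k\,|Q_t|^2.
\end{equation}
Now $Q\in\G\otimes\overline\G$ has weight $d=m+k\mu\geq0$. Fix $y$ with $Q(y,\cdot)\not\equiv0$, and
take a point of the unit circle at which $|Q(y,\cdot)|$ is largest. In polar coordinates we find, at
this point, $4QQ_{t\bar t}\leq d^2Q^2=4|Q_t|^2$. This is compatible with \eqref{E:det} only if $d=0$.
Then $Q$ is constant, and Step~II is proved.

In particular, there are no non-zero rigid fields of positive weight, and $A|_V$ is not nilpotent for a
non-zero rigid field of weight $0$.

\smallskip
Before going on, suppose that a rigid field $Y$ equals $[T,Z]$, with $Z\in\g$ homogeneous. Then
$Z=-iwY+Z_0$, where $Z_0$ does not depend on $w$. The function $c:=-iY\rho_0$ is real, and the tangency
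of $Z$ becomes
\begin{equation}\label{E:once}
2\re(Z_0\rho_0)=cP,\qquad\text{equivalently}\qquad Z\rho_0+\overline Z\rho_0=c\rho_0 .
\end{equation}

\smallskip
\noindent\textbf{Step III.} \emph{If $Y\in\g_0$ is rigid and $Y=[T,Z]$ with $Z\in\g_m$, then $Y=0$.}

Here $b$ is a multiple of $t^m$, while $AP$ has only mixed terms in $(t,\bar t)$. So \eqref{E:rigid}
forces $b=0$, and $c=-iAP$. The function $Z_0\rho_0$ has weight $2m$, and its degree in $\bar t$ is less
than $m$. Its mean over every circle $\{(y,e^{i\theta}t)\}$ is therefore zero. By \eqref{E:once}, the
same is true of $P\cdot AP$. Since $A$ has weight $0$, it commutes with rotations of $t$. Hence $A$
annihilates the circular mean of $P^2$, and so does $\overline A$.

Consequently, $\int_0^{2\pi}P_\tau(y,e^{i\theta}t)^2\,d\theta$ is independent of $\tau$. This holds
first for small $\tau$, and then for all $\tau$ by real-analyticity. But $P_\tau(y,e^{i\theta}t)$ is a
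trigonometric polynomial of bounded degree in $\theta$. So $\tau\mapsto P_\tau(y,t)$ is bounded on $\C$.
It is subharmonic by Step~I, hence constant. Thus $AP=0$, and $Y=0$.

\smallskip
\noindent\textbf{Step IV.} \emph{If $Y\in\g_\mu$ is rigid and non-zero, $\mu<0$, and $Y=(\ad T)^JZ$ with
$Z\in\g_{\mu+Jm}$, then $J\leq2$.}

Let $k$ be as in Step~II. There are two cases.

\smallskip
\noindent\textbf{Case (i)} $k\geq2$. Suppose that $J\geq2$. Then $Y=[T,Z']$ and $Z'=[T,Z'']$, with
$Z',Z''\in\g$ homogeneous. The field $[Y,Z']=[T,[Y,Z'']]$ is rigid, of weight $m-2m/k\geq0$. By Steps~II
and III, it is zero. Now apply $Y^{2k-1}$ to the identity
\[
Z'\rho_0+\overline{Z'}\rho_0=-\tfrac i2\,Y(\rho_0^2)
\]
given by \eqref{E:once}. The left-hand side becomes $(Z'+\overline{Z'})Y^{2k-1}\rho_0=0$. The right-hand
side becomes $-\frac i2\binom{2k}{k}(Y^k\rho_0)^2\neq0$. This is a contradiction.

\smallskip
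\noindent\textbf{Case (ii)} $k=1$. Then $Y$ is a multiple of $T$. Suppose that $J\geq3$. The field
$(\ad T)^{J-3}Z$ has weight $2m$, and is of the form
\[
\alpha w^3\partial_w+\sum_{j\leq2}w^j(A_j+b_j\partial_w),\qquad\alpha\in\C^*.
\]
Here the $A_j$ have non-negative weight and the $b_j$ have positive weight. So this field preserves the
ideal $\G_+[w]$, and induces $\alpha w^3\partial_w$ on $\G[w]/\G_+[w]=\C[w]$. But $i\partial_w$ and
$\alpha w^3\partial_w$ generate an infinite-dimensional Lie algebra, while $\g$ is finite-dimensional.

\smallskip
\noindent\textbf{Step V.} \emph{Completion of the proof.}

By Theorem~\ref{T:model}(a), the forms $dq_i^*$ have a dual basis $\partial_1,\dots,\partial_n$. Each
$\partial_i$ is a formal series of homogeneous algebraic vector fields on $S\times\C^*$, of weights at
least $-k_i$. Put
\[
X^*:=\sum_i(Xq_i)^*\,\partial_i+(Xw)^*\,\partial_w .
\]
Since $(\det\partial q/\partial z)^*\neq0$, the chain rule gives $X^*F^*=(XF)^*$ for all $F$. In
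particular $X^*\neq0$. Let $Z$ be its homogeneous part of least weight. It is polynomial in $w$, and the
last identity shows that it preserves $\G[w]$.

By hypothesis, $X\rho+\overline X\rho=a\rho$ for a formal series $a$, and the pullback of $\rho$ is
$\rho_0$ plus terms of higher weight. So $2\re(Z\rho_0)$ is either zero or the lowest-weight part of the
pullback of $a\rho$. In both cases it is a multiple of $\rho_0$. Thus $Z\in\g$.

Write $X=\sum_jw^jX_j$, with $X_j$ independent of $w$, and let $J$ be the degree of $Z$ in $w$. Then
$Y:=(\ad T)^JZ=A+b\,\partial_w$ is a non-zero rigid field, of weight $\mu$ say. Up to a constant factor,
it is the lowest-weight part of $X_j^*$ for $j=J$. By Step~II, $\mu\leq0$. Assume now that the $2$-jet of
$X$ vanishes.

If $\mu=0$, then $J=0$ by Step~III. For $F\in\C[[z]]$ whose leading form has weight $d$, $A^l\widehat F$
is the weight-$d$ part of $(X_0^lF)^*$. This is zero for large $l$, because $X_0$ raises orders of
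vanishing. So $A|_V$ is nilpotent, contrary to Step~II.

If $\mu<0$, then $J\leq2$ by Step~IV, and so $X_J$ vanishes at the origin. It follows that no element of
$Y(\G[w])$ has a constant term. Hence $Y^k\rho_0$ has no constant term for any $k\geq1$, again contrary
to Step~II. \qed

\section{Proofs of the Main Theorems}\label{S:main}

The idea for the first Main Theorem is as follows. Along the family $S$, the domain $\Omega$ looks the
same at all small scales. Proposition~\ref{P:harnack} then shows that $f-\id$ can shrink by at most a
fixed factor from one scale to the next.

\begin{proof}[\textbf{The proof of Main Theorem~\ref{MT:BK}}]
Take the data of Theorem~\ref{T:model}. Put $\Phi_s(y,t,w)=(y(st),s^mw)$, so that
$\rho_s=s^{-m}\rho\circ\Phi_s\to\rho_0$ by Lemma~\ref{L:lead}. Fix a point $a\in\{\rho_0=0\}$, with
$t\neq0$, at which this hypersurface is strongly pseudoconvex. Near $a$, the map
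$\widehat q=(\widehat q_1,\dots,\widehat q_n,w)$ is biholomorphic. There are holomorphic coordinates
$(x_1,x')$ centred at $a$ in which
\[
\rho_0=2\re x_1+|x'|^2+O(|x_1||x|+|x|^3).
\]

\smallskip
\noindent\textbf{Step I.} \emph{The choice of $\ell$.}

Let $W'=\{|\xi|<3,\ \re\xi_1>-\frac12\}$. In the coordinates above, consider the standard scaling maps
\[
\chi(\xi)=\left(\frac{\eta^2(\xi_1-1)}{2(\xi_1+1)},\ \frac{\eta\,\xi'}{\xi_1+1}\right),\qquad\eta>0.
\]
As $\eta\to0$, $\eta^{-2}|1+\xi_1|^2\rho_0\circ\chi$ tends to $|\xi|^2-1$ in $C^2(\overline{W'})$. Fix a
smooth cut-off function $\vartheta$ that equals $1$ for $\re\xi_1\geq-\frac14$ and $0$ for
$\re\xi_1\leq-\frac13$. For small $s\geq0$, set
\[
r_s=\vartheta\,\eta^{-2}|1+\xi_1|^2\rho_s\circ\chi+(1-\vartheta)(|\xi|^2-1),\qquad
D_s=\{\xi\in2\B:r_s<0\}.
\]
Fix $\eta$ so small that $r_0$ is within $\eps_0/2$ of $|\xi|^2-1$, and $\widehat q\circ\chi$ is
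biholomorphic near $\overline{W'}$. Then $D_s$ is $\eps_0$-round for all small $s$.

Let $\delta_\lambda(y,t,w)=(y,\lambda t,\lambda^mw)$ and
$\Lambda=\chi^{-1}\circ\delta_\lambda\circ\chi$. Fix $\lambda<1$ so close to $1$ that $\Lambda$ is a
$2$-Lipschitz map of $\overline\B\cap\overline W$ into $W'$, and $K_1\subset\Lambda(K_2)$. Put
$k=\max(k_1,\dots,k_n,m)$, and choose an integer $\ell>k$ such that
\begin{equation}\label{E:ell}
2C_0\lambda^{\ell-k}<1.
\end{equation}
All these choices depend only on $R$.

\smallskip
\noindent\textbf{Step II.} \emph{Rescaling $f$.}

Let $\Gamma_s=\Phi_s\circ\chi$, and let
\[
\Psi_s(z,w)=\big(s^{-k_1}q_1(z),\dots,s^{-k_n}q_n(z),s^{-m}w\big).
\]
Then $\Psi_s\circ\Gamma_s\to\widehat q\circ\chi$ uniformly near $\overline{W'}$. Hence, for small $s$,
$\Gamma_s$ is injective on $W'$, and there
\[
|\Gamma_s|\leq Cs,\qquad\|(d\Gamma_s)^{-1}\|\leq Cs^{-k}.
\]
Let $f$ be as in the theorem, and let $\xi\in D_s\cap W$. Then $\Gamma_s(\xi)\in\Omega\cap U$. The segment
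from $\Gamma_s(\xi)$ to $f(\Gamma_s(\xi))$ has length $O(s^\ell)$, so it lifts to a path in $W'$ of
length $O(s^{\ell-k})$. Thus $g_s:=\Gamma_s^{-1}\circ f\circ\Gamma_s$ is well defined and holomorphic on
$D_s\cap W$, and
\begin{equation}\label{E:small}
|g_s-\id|\leq C's^{\ell-k}.
\end{equation}
For small $s$, $g_s$ takes values in $2\B\cap\{\vartheta=1\}$. Since $f$ maps into $\Omega$, it follows
that $g_s$ maps $D_s\cap W$ into $D_s$.

\smallskip
\noindent\textbf{Step III.} \emph{Comparing scales.}

Let $\omega(s)=\sup_{K_2}|g_s-\id|$. We have $\Gamma_{\lambda s}=\Gamma_s\circ\Lambda$. So
$g_s(\Lambda(\xi))=\Lambda(g_{\lambda s}(\xi))$ whenever $\xi\in K_2$, $\Lambda(\xi)\in K_1$, and $s$ is
small. By Proposition~\ref{P:harnack},
\[
\omega(s)\leq C_0\sup_{K_1}|g_s-\id|\leq2C_0\,\omega(\lambda s).
\]
Iterating, and using \eqref{E:small}, we get
\[
\omega(s)\leq C's^{\ell-k}\big(2C_0\lambda^{\ell-k}\big)^j\quad\text{for every }j.
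\]
By \eqref{E:ell}, $\omega(s)=0$. So $f$ is the identity on a non-empty open set, and therefore on
$\Omega\cap U$.
\end{proof}

For the second Main Theorem we need the one-sided extension of CR functions.

\begin{result}[Tr\'epreau \cite{Tr}; see also \cite{BER}]\label{R:ext}
Let $M$ be a smooth pseudoconvex hypersurface that contains no germ of a complex hypersurface at $p$.
Every germ at $p$ of a smooth CR function on $M$ extends holomorphically to the pseudoconvex side of $M$
near $p$, and the extension is smooth up to $M$.
\end{result}

\begin{proof}[\textbf{The proof of Main Theorem~\ref{MT:jets}}]
Composing one germ with the inverse of the other, we obtain a smooth CR automorphism $f$ of $(M,0)$ with
the $2$-jet of the identity. Let $\Omega$ be the pseudoconvex side of $M$. By Result~\ref{R:ext}, $f$
extends holomorphically to $\Omega$ near $0$, smoothly up to $M$. Its Taylor series $F$ at $0$ is a formal
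holomorphic map that preserves the ideal $(\rho)$. Since $T_0M$ spans $\C^{n+1}$ over $\C$, $F$ also has
the $2$-jet of the identity.

Composition with $F$ is unipotent modulo every power of the maximal ideal. Its logarithm is a formal
holomorphic vector field $X$ whose $2$-jet vanishes. The logarithm of composition with $(F,\overline F)$
is $X+\overline X$, which therefore preserves $(\rho)$. By Theorem~\ref{T:formal}, $X=0$. Hence $f-\id$
vanishes to infinite order at $0$.

Since $f$ preserves $M$ and $df(0)=\id$, we have $\rho\circ f=a\rho$ on $\overline\Omega$ near $0$, with
$a$ smooth and $a(0)=1$. So $f$ maps $\Omega$ into $\Omega$ near $0$. By Main Theorem~\ref{MT:BK}, $f$ is
the identity.
\end{proof}

\end{document}
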